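\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=3cm]{geometry}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Fbar}{\bar{\mathbb{F}}_p}
\newcommand{\HH}{\mathrm{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\fu}{\mathfrak{u}}
\newcommand{\Ad}{\mathrm{Ad}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\pd}{\partial}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\begin{document}
\title{Nilpotency and relations in the pro-$l$-unipotent\\ fundamental group of a smooth variety}
\author{Claude}
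\date{Autonomous unpublished manuscript}
\maketitle
\tableofcontents

\section*{Introduction}
\addcontentsline{toc}{section}{Introduction}

In \cite{Pr}, Pridham applied the weights of \cite{Weil2} to the $\Q_l$-Malcev Lie algebra $\cL$ of a smooth variety $X$ over $\Fbar$. He showed that $\cL$ has a presentation on the generators $\HH^1(X,\Q_l)^\vee$ whose relations are quadratic if $X$ is proper, and have bracket length at most four in general. The complex analogues are in \cite{DGMS} and \cite{Morgan}, and there are extensions to other completions in \cite{Pr2} and to other ground fields in \cite{HW}. This paper asks how far these restrictions can be strengthened.

For proper varieties, the natural candidate is a bound on nilpotency. The known non-abelian nilpotent K\"ahler groups of \cite{SV}, \cite{Ca} and \cite{CT} have class two, and Campana asked whether higher class is possible. The bound two has been proved under extra geometric hypotheses, for Malcev completions in \cite{Ro} and for linear quotients in \cite{CDHP}. Polevoy and Rogov \cite{PR} recently found an affine surface of class three. They report further quasi-projective examples due to Shimoji, and record the compact case as open.

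Our main result is that, for the Lie algebras of Pridham's theorem, there is no bound even in the projective case. For every $n\ge2$, and in every characteristic except $2$, we construct a smooth projective surface whose Malcev Lie algebra is finite-dimensional of class exactly $n$ (Theorems \ref{top} and \ref{alg}). Its pro-$l$ fundamental group is nilpotent of class $n$ for almost all $l$. Moreover, every finite-dimensional nilpotent Lie algebra embeds in one of these Malcev Lie algebras (Corollary \ref{universal}). So no identity holds in all of them, and in particular their derived length is unbounded. These are results about completions: we do not prove that the discrete fundamental groups are nilpotent.

The surfaces are abelian covers of the plane, in the manner of Hirzebruch \cite{Hi}, with one elliptic pencil for each edge of an $n$-cube. Every square of the cube gives relations between cup products. These are cohomological forms of Beta function identities such as
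$$
B(\alpha,\beta)B(\alpha+\beta,\gamma)=B(\alpha,\gamma)B(\alpha+\gamma,\beta),
$$
familiar from the inductive structure of Fermat varieties \cite{SK}. Section \ref{cubes} shows that such relations force nilpotency, and Section \ref{covers} constructs the surfaces.

For varieties which need not be proper, we sharpen the presentation of \cite{Pr} and show that its bound is optimal. The relations of weights three and four can all be taken to be single commutators, so the quartic terms lie in the second derived algebra (Theorem \ref{commutators}). They cannot be removed: in every positive characteristic there is a surface for which length three does not suffice (Theorem \ref{four}).

Throughout, $\Gamma_r$ denotes the lower central series, $L(V)$ the free pro-nilpotent Lie algebra on $V$, and $\fu_{r}$ the Lie algebra of strictly upper triangular $r\times r$ matrices. The prime $l$ is invertible in the ground field.

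\section{Nilpotent Lie algebras from cubes}\label{cubes}

Fix $n\ge2$, and let $C$ be the set of subsets of $\{1,\dots,n\}$, regarded as the vertices of a cube. Write $a+i$ for the symmetric difference of $a$ and $\{i\}$.

\begin{definition}
An \emph{edge} of direction $i$ is an ordered pair $e=ab$ with $b=a+i$. Its reverse is $\bar e=ba$. A \emph{geodesic} is a path whose edges have distinct directions. A \emph{circuit} is a set of four edges $ab,bd,dc,ca$ going round a square of the cube. Two distinct edges are \emph{linked} if they lie in a common circuit.
\end{definition}

Thus the edges linked to an edge $uv$ of direction $i$ are
\begin{equation}\label{linked}
(u+j,\,u),\qquad (v,\,v+j),\qquad (v+j,\,u+j),\qquad\text{for } j\ne i.
\end{equation}

\begin{definition}
A \emph{cube algebra} is a Lie algebra $\g$ over a field, generated by elements $x_e$ indexed by the edges, such that:
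\begin{enumerate}
\item[(C1)] $[x_e,x_f]=0$ unless $e$ and $f$ are linked;
\item[(C2)] if $e,f,g,h$ are the edges of a circuit, in any order, then $[x_e,x_f]=\lambda[x_{\bar g},x_{\bar h}]$ for some scalar $\lambda\ne0$.
\end{enumerate}
\end{definition}

Fix a cube algebra $\g$.

\begin{lemma}
Let $e_1,\dots,e_r$ be a geodesic from $a$ to $d$. All bracketings of $x_{e_1},\dots,x_{e_r}$, in this order, are equal. The subspace $Z_{ad}$ spanned by their common value depends only on $a$ and $d$.
\end{lemma}
\begin{proof}
Non-consecutive edges of a geodesic are not linked. So if $u,v,w$ are brackets of three successive segments, then $[u,w]=0$, and hence $[u,[v,w]]=[[u,v],w]$. This proves the first statement.

Any two geodesics from $a$ to $d$ are related by interchanges of consecutive directions. Using a bracketing which contains $[x_{e_k},x_{e_{k+1}}]$, we see from (C2) that such an interchange multiplies the value by a non-zero scalar.
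\end{proof}

Let $I$ be the set of directions in which $a$ and $d$ differ. Say that an edge \emph{prolongs} $(a,d)$ if its direction is not in $I$, and it starts at $d$ or ends at $a$.

\begin{lemma}\label{prolong}
If $|I|\ge2$ and $f$ does not prolong $(a,d)$, then $[Z_{ad},x_f]=0$.
\end{lemma}
\begin{proof}
It suffices to find a geodesic from $a$ to $d$ with no edge linked to $f$. Applying a symmetry of the cube, assume that $a=\emptyset$ and $d=I$, so that every step of the geodesic adds an element. Let $f=uv$ have direction $i$. We must avoid the edges \eqref{linked}.

Suppose $i\notin I$. Edges of the third kind cannot occur, so it is enough not to arrive at $u$ or depart from $v$. At most one of $u,v$ is a subset of $I$. If it is neither $\emptyset$ nor $I$, avoid it by starting in a direction which it does not contain. The cases $u=\emptyset$ and $v=I$ are harmless, and the cases $u=I$ and $v=\emptyset$ are excluded by hypothesis.

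Suppose $i\in I$ and $i\in v$. Edges of the third kind remove an element, so again they cannot occur. If $v\not\subset I$, any geodesic will do. If $v\subsetneq I$, start in a direction in $I\setminus v$. If $v=I$, start in direction $i$.

Finally, suppose $i\in I$ and $i\in u$. If $u\subset I$, take a geodesic containing $\bar f$. Otherwise no geodesic meets $u$ or $v$, and at most one edge of the third kind joins two subsets of $I$. Since $|I|\ge2$, we can make the step in direction $i$ along a different edge.
\end{proof}

\begin{lemma}\label{central}
If $e,e'$ are opposite sides of a circuit, then $[x_e,x_{e'}]$ is central.
\end{lemma}
\begin{proof}
Let $f$ be an edge, of direction $j$. By (C2) we may pass to the other two sides of the square, and so assume that $e,e'$ have direction $i\ne j$. Then $[x_e,x_f]$ is zero, or lies in some $Z_{ad}$ with $I=\{i,j\}$. It commutes with $x_{e'}$ by Lemma \ref{prolong}. Likewise $[x_{e'},x_f]$ commutes with $x_e$. Now apply the Jacobi identity.
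\end{proof}

\begin{proposition}\label{nilpotent}
For $r\ge3$, the brackets of length $r$ in the $x_e$ span the sum of the $Z_{ad}$ with $a,d$ at distance $r$. In particular $\Gamma_{n+1}\g=0$.

If $a_0,\dots,a_n$ are the vertices of a geodesic, the subalgebra generated by the $x_{a_{k-1}a_k}$ is $\sum_{j<k}Z_{a_ja_k}$.
\end{proposition}
\begin{proof}
A bracket of two generators is zero, or lies in some $Z_{ad}$, or is central by Lemma \ref{central}. Bracketing $Z_{ad}$ with a prolonging edge gives the space attached to the longer geodesic. Both statements now follow from Lemma \ref{prolong}, by induction on length.
\end{proof}

The axioms do not ensure that the $Z_{ad}$ are non-zero, since the scalars in (C2) might be inconsistent around a three-dimensional face. In our examples, consistency will come from Lemma \ref{signs}.

\section{Abelian covers of the plane}\label{covers}

\subsection{Construction}

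Work over an algebraically closed field $k$ of characteristic different from $2$. Give $\PP^n$ coordinates $t,s_1,\dots,s_n$, and put
$$
t_a=t+\sum_{i\in a}s_i\qquad(a\in C).
$$
No three vertices of the cube are collinear. So the only linearly dependent triples among the forms $t_a,s_i$ are the triples $t_a,t_{a+i},s_i$.

Choose a plane in $\PP^n$ which is \emph{general}, meaning that all the other triples remain independent on it. The forms cut out an arrangement of lines. It has one triple point $p_e=p_{\bar e}$ for each unoriented edge, and otherwise only double points. Let $P$ be the blow-up of the plane at the $p_e$. Write $P_e$ for the exceptional curves and $T_a,S_i$ for the strict transforms of the lines. Together these form a divisor $D$ with normal crossings.

Let $M$ be the group of formal sums $m=\sum_{a\in C}m_a[a]$ with $m_a\in\Z/4$ and $\sum m_a=0$. It is generated by the elements $\pd(ab)=[b]-[a]$. Put
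$$
\epsilon_a=(-1)^{|a|},\qquad \tau_a=t_a^{\epsilon_a}\prod_{i\in a}s_i^2 .
$$
Each $\tau_a$ has degree $1$ modulo $4$. Hence $\tau^m=\prod\tau_a^{m_a}$ has degree divisible by $4$, and defines a class in $k(P)^*/k(P)^{*4}$. Its orders $\nu_B(m)\in\Z/4$ along the components $B$ of $D$ are
\begin{equation}\label{orders}
\nu_{T_a}(m)=\epsilon_am_a,\qquad \nu_{S_i}(m)=2\sum_{a\ni i}m_a,\qquad
\nu_{P_e}=\nu_{T_a}+\nu_{T_b}+\nu_{S_i},
\end{equation}
where $e=ab$ has direction $i$. In particular $m\mapsto\tau^m$ is injective.

\begin{definition}
Let $\pi:X_n\to P$ be the normalisation of $P$ in the field generated by fourth roots of all the $\tau^m$. It is Galois, with group $G=\Hom(M,\mu_4)$.
\end{definition}

\begin{lemma}\label{smooth}
The projective surface $X_n$ is smooth. If $k=\Fbar$, it is the special fibre of a smooth projective scheme over $W(k)$, whose geometric generic fibre is given by the same construction.
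\end{lemma}
\begin{proof}
Let $B,B'$ be components of $D$ which meet. The cyclic subgroup of $\Hom(M,\Z/4)$ generated by $\nu_B$ has a unique element of order two, namely $m\mapsto2\sum_{c\in A}m_c$, where
$$
A=\{a\},\quad\{c:i\in c\},\quad\{a,b\}\qquad\text{for}\qquad B=T_a,\quad S_i,\quad P_{ab}.
$$
Two such elements agree only if their sets $A$ are equal or complementary. This never happens for $B$ and $B'$, because the pairs which meet have the form $(T_a,T_c)$, $(S_i,S_j)$, $(P_{ab},T_a)$, or $(P_{ab},S_i)$ with $b=a+i$. So the two cyclic subgroups intersect trivially, and the image of $(\nu_B,\nu_{B'})$ in $(\Z/4)^2$ is the product of the two images.

It follows that, \'etale locally, $\pi$ is a disjoint union of maps $(u,v)\mapsto(u^r,v^{r'})$ with $r,r'$ dividing $4$. Hence $X_n$ is smooth. If we lift the plane to $W(k)$, then $D$ lifts to a relative normal crossings divisor, and the same local description holds over $W(k)$.
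\end{proof}

If $e=ab$ has direction $i$, then $\tau^{\pd e}=(t_at_b/s_i^2)^{\epsilon_b}$ modulo fourth powers. So $k(X_n)$ is generated over $k(P)$ by the functions
$$
y_e=y_{\bar e}=(t_at_b/s_i^2)^{1/4}.
$$
Let $E$ be the smooth projective model of $y^4=x(x-1)$, which has genus one. Naming the ends so that $i\in b$, we obtain a morphism
$$
\phi_e=\phi_{\bar e}=(-t_a/s_i,\ y_e):X_n\to E,
$$
lying over the projection from $p_e$.

\subsection{Holomorphic one-forms}

For the rest of this section, take $k=\CC$, write $X=X_n$, and use complex coefficients. Let $\HH^j(X)_m$ be the subspace on which $G$ acts as it does on $(\tau^m)^{1/4}$. The space $\phi_e^*\HH^1(E)$ is spanned by $dx/y^3$ and its conjugate, which have characters $\pm\pd e$. For each edge $e$, choose
$$
0\ne\xi_e\in\phi_e^*\HH^1(E)\cap\HH^1(X)_{\pd e}.
$$
We will show that these classes span $\HH^1(X)$. The method, working one character at a time and using local monodromy, is standard for arrangements (compare \cite{Is}, \cite{CDO}).

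Fix a non-zero holomorphic form $\omega\in\HH^1(X)_m$. Since $P$ is rational, $m\ne0$. Abbreviate $\nu_B(m)$ to $\nu(B)$. If $\nu(B)\ne0$, then $\omega$ restricts to zero on the curves above $B$, because their inertia group fixes them pointwise and acts non-trivially on $\omega$. Call an edge $e$ \emph{active} if $\omega$ has non-zero restriction to the curves above $P_e$. Note that $G$ permutes these curves transitively.

\begin{lemma}\label{active}
\begin{enumerate}
\item If $e=ab$ is active, of direction $i$, then $\nu(T_a)=\nu(T_b)=1$ and $\nu(S_i)=2$. The restriction of $\omega$ to a curve above $P_e$ is determined by $m$ up to a scalar.
\item Every vertex $a$ with $m_a\ne0$ lies on an active edge.
\end{enumerate}
\end{lemma}
\begin{proof}
1. We have $\nu(P_e)=0$, so $\tau^m$ has a representative $h$ which is a unit at the generic point of $P_e$. The restriction of $\omega$ is $h^{1/4}$ times a rational form on $P_e\cong\PP^1$. The orders of this multivalued form sum to $-2$, and they all exceed $-1$ because $\omega$ is holomorphic. At the points where $P_e$ meets $T_a,T_b,S_i$, they are congruent modulo $\Z$ to $\nu(T_a)/4$, $\nu(T_b)/4$, $\nu(S_i)/4$. Elsewhere they are integers. As $\nu(S_i)$ is even, the orders are at least $-\frac34,-\frac34,-\frac12$ at the three points and at least $0$ elsewhere. So equality holds everywhere, which proves both claims.

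2. Let $Z$ be the pullback to $X$ of the line $t_a=0$, so $Z^2>0$. If no edge at $a$ is active, $\omega$ restricts to zero on every component of $Z$. The classes in $\HH^1(X)$ with this property form a rational sub-Hodge structure. They therefore define a non-constant map from $X$ to an abelian variety which contracts every component of $Z$. The pullback $N$ of an ample class is then nef and numerically non-zero, with $N\cdot Z=0$. This contradicts the Hodge index theorem.
\end{proof}

\begin{lemma}\label{parallel}
Let $e=ab$ be active, of direction $i$, and let $cd\ne e,\bar e$ also have direction $i$. If $\{c,d\}=\{a+j,b+j\}$ for some $j$, then $\nu(T_c)+\nu(T_d)+\nu(S_j)=0$. Otherwise $\nu(T_c)+\nu(T_d)=0$.
\end{lemma}
\begin{proof}
The form $\omega$ defines a class in $\HH^1(\pi_1(P\setminus D),\CC_\chi)$, where the character $\chi$ takes the meridian of $B$ to $(\sqrt{-1})^{\nu(B)}$. Our plane is transverse to all strata of the hyperplane arrangement in $\PP^n$. By the Zariski--Lefschetz theorem (\cite{Di}, Theorem 1.6.5), $P\setminus D$ has the same fundamental group as the complement of that arrangement. We may therefore pull our class back to the group $\Pi$ of the complement in $\CC^{n+1}$. Let $\theta$ be a cocycle representing it.

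Let $\Pi_e\subset\Pi$ be the image of the local fundamental group at a point of the connected open stratum of $\{t_a=s_i=0\}$. It is well defined up to conjugacy. The restriction of $\theta$ to $\Pi_e$ is not a coboundary. For otherwise $\omega$ would have a single-valued primitive above a small ball around $p_e$, first away from $D$ and then, being holomorphic, everywhere. This primitive would be constant on the compact curves above $P_e$.

Now take a general point of $F=\{t_a=t_c=s_i=0\}$. Near it, the arrangement is the product of a ball in $F$ with a central arrangement in a ball of $\CC^3$. Scalar rotation of $\CC^3$ gives a central element of the local group, whose image $g\in\Pi$ commutes with a conjugate of $\Pi_e$. For $h$ in that conjugate, $\theta(gh)=\theta(hg)$ gives
$$
(\chi(g)-1)\,\theta(h)=(\chi(h)-1)\,\theta(g).
$$
Since $\theta$ is not a coboundary there, $\chi(g)=1$.

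The loop $g$ is homologous to the sum of the meridians of the hyperplanes containing $F$. Reducing modulo $s_i$ and using our list of dependent triples, we see that these are given by $t_a,t_b,s_i,t_c,t_d$, together with $s_j$ in the first case of the statement. The first three contribute $\nu(P_e)=0$.
\end{proof}

\begin{proposition}\label{hone}
The classes $\xi_e$ form a basis of $\HH^1(X)$.
\end{proposition}
\begin{proof}
They are independent, having distinct characters. Given $\omega$ as above, Lemma \ref{active} shows that $\nu(T_c)\in\{0,1\}$ for all $c$, and that there is an active edge $e=ab$, of direction $i$ say.

As the $\nu(S_j)$ are even, Lemma \ref{parallel} gives $\nu(T_c)=\nu(T_{c+i})$ for all $c$. Then \eqref{orders} gives $\nu(S_j)=0$ for $j\ne i$. Applying Lemma \ref{parallel} again, we find that $\nu(T_c)=0$ for $c\ne a,b$. So $m=\pm\pd e$.

For any non-zero holomorphic form of this character, the only possible active edge at $a$ is $e$, up to orientation. By Lemma \ref{active}, restriction to a curve above $P_e$ therefore embeds the space of such forms in a line, and $\omega$ is a multiple of $\phi_e^*(dx/y^3)$. The Hodge decomposition completes the proof.
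\end{proof}

\subsection{Cup products}

\begin{proposition}\label{cup}
For $e\ne f$, the product $\xi_e\xi_f$ is non-zero. If $e,f,g,h$ are the edges of a circuit, in any order, then
\begin{equation}\label{square}
\xi_e\xi_f=\lambda\,\xi_{\bar g}\xi_{\bar h}
\end{equation}
for some $\lambda\ne0$. These relations span the kernel of $\bigwedge^2\HH^1(X)\to\HH^2(X)$.
\end{proposition}
\begin{proof}
If $f\ne e,\bar e$, then $(\phi_e,\phi_f):X\to E\times E$ is surjective, so it is injective on cohomology and $\xi_e\xi_f\ne0$. The class $\xi_e\xi_{\bar e}$ is a non-zero multiple of $\pi^*(H-P_e)$, where $H$ is the class of a line. These classes, one for each unoriented edge, are linearly independent. They are the only products with trivial character.

Suppose that distinct pairs $\{e,f\}$ and $\{e',f'\}$ give the same non-trivial character. Then the chain $e+f+\bar e'+\bar f'$ has boundary divisible by $4$. If the boundary were non-zero, it would have coefficients $4$ and $-4$, forcing $e=f$. So the chain is a cycle. Its edges do not cancel in pairs, so they form a circuit, and $\{e',f'\}$ is determined by $\{e,f\}$. It remains only to prove \eqref{square}.

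First let $n=2$, and put $m=\pd e+\pd f$. It suffices to show that $\dim\HH^2(X)_m=1$. By Proposition \ref{hone} and Poincar\'e duality, $\HH^j(X)_m=0$ for $j\ne2$. The $m$-part of $\pi_*\CC$ is the extension by zero of a rank one local system on
$$
U_m=P\setminus\bigcup_{\nu_B(m)\ne0}B.
$$
So $\dim\HH^2(X)_m$ is the Euler characteristic of $U_m$. There are two cases, in which we read off the orders from \eqref{orders}.
\begin{enumerate}
\item If $e,f$ are consecutive, then $m=[d]-[a]$ for opposite vertices $a,d$. The order is odd on $T_a$, $T_d$ and the four exceptional curves, is $2$ on $S_1$ and $S_2$, and is $0$ on the other two lines.
\item If $e,f$ are opposite, the order has a single odd value on all four $T_a$, is $2$ on the four exceptional curves, and is $0$ on $S_1$ and $S_2$.
\end{enumerate}
In both cases $U_m$ is the complement in $\PP^2$ of four lines in general position. Its Euler characteristic is $3-(8-6)=1$.

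For general $n$, take a square with smallest vertex $a$ and directions $i,j$. The forms $t_a,s_i,s_j$ are coordinates on our plane. Over it, the four functions $y_e$ of the square generate the function field of a copy $X_\square$ of $X_2$. Since $P$ dominates the blow-up at the four triple points of the square, we have a morphism $X\to X_\square$. The eight classes $\xi_e$ are pulled back from the corresponding classes on $X_\square$, with all edges reversed if $|a|$ is odd. So \eqref{square} follows from the case $n=2$.
\end{proof}

\begin{lemma}\label{signs}
Fix a vertex $o$, and call an edge outward if it leads away from $o$. The classes of the outward edges can be rescaled so that
$$
\xi_{ab}\xi_{bd}+\xi_{ac}\xi_{cd}=0
$$
whenever $ab,bd$ and $ac,cd$ are the two outward paths across a square.
\end{lemma}
\begin{proof}
We use a variety on which long products do not vanish. The fourth roots of the $\tau^m$ define an \'etale $G$-cover of the complement of the arrangement in $\PP^n$, restricting to our cover over the plane. The functions $y_e$ extend to it, and hence so do the maps to $E$ and to the surfaces $X_\square$. Let $Y$ be a smooth projective compactification on which all these maps are morphisms. The $\xi_e$, being pulled back from $E$, define classes on $Y$. These satisfy \eqref{square} with the same constants as on $X$, since both sets of relations are pulled back from the $X_\square$.

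If $a_0,\dots,a_r$ are the vertices of a geodesic, the forms $t_{a_0},\dots,t_{a_r}$ are linearly independent on $\PP^n$. So the edges of the geodesic define a surjection $Y\to E^r$, and the product of their classes is non-zero in $\HH^r(Y)$. By \eqref{square}, the line spanned by this product depends only on the end points.

For each vertex $a$, choose a generator $\eta_a$ of the line given by the geodesics from $o$ to $a$, with $\eta_o=1$. For an outward edge $ab$ of direction $i$, rescale $\xi_{ab}$ so that
$$
\eta_a\xi_{ab}=(-1)^{r}\eta_b,
$$
where $r$ is the number of directions $j<i$ in which $a$ differs from $o$. The two paths across a square then carry opposite signs, so
$$
\eta_a\xi_{ab}\xi_{bd}=-\eta_a\xi_{ac}\xi_{cd}\ne0.
$$
Thus the constant in \eqref{square} is $-1$.
\end{proof}

\section{Structure of the fundamental group}

\subsection{The topological fundamental group}

Let $X$ be a smooth complex projective variety. By \cite{DGMS}, with the descent to $\Q$ in \cite{Su}, the rational Malcev Lie algebra of $\pi_1(X)$ is the quotient of $L(\HH_1(X,\Q))$ by the closed ideal generated by the image of the dual cup product
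$$
\HH_2(X,\Q)\to{\textstyle\bigwedge^2}\HH_1(X,\Q).
$$

\begin{theorem}\label{top}
The rational Malcev Lie algebra $\g$ of $X_n(\CC)$ is finite-dimensional, of nilpotency class exactly $n$. More precisely,
$$
\dim\Gamma_r\g/\Gamma_{r+1}\g=
\begin{cases}
2^n\binom nr&r\ne2,\\[2pt]
3\cdot2^{n-1}\binom n2&r=2.
\end{cases}
$$
It contains a subalgebra isomorphic to $\fu_{n+1}(\Q)$.
\end{theorem}
\begin{proof}
Let $(x_e)$ be the basis of $\HH_1(X_n,\CC)$ dual to $(\xi_e)$. The relations of $\g_\CC$ form the annihilator of the kernel of the cup product. By Proposition \ref{cup}, they are spanned by the brackets $[x_e,x_f]$ of unlinked edges, and by one element
$$
\lambda[x_e,x_f]+[x_{\bar g},x_{\bar h}]
$$
for each relation \eqref{square}. So they define a cube algebra. By Proposition \ref{nilpotent} it is nilpotent of class at most $n$, and completion leaves it unchanged.

The formula is clear for $r=1$. For $r=2$, each square carries twelve linked pairs, which the relations identify in twos.

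For $r\ge3$, fix a vertex $o$ and normalise as in Lemma \ref{signs}. Let $N_{ab}$ be the matrix units indexed by $C$. Put $\rho(x_{ab})=N_{ab}$ for outward edges, and $\rho(x_e)=0$ for the others. Lemma \ref{signs} says that
$$
\sum_{e,f}\xi_e\xi_f\otimes\rho(x_e)\rho(x_f)=0.
$$
Pairing with $\HH_2(X_n,\CC)$ shows that $\rho$ kills the relations, so it is a representation of $\g_\CC$. It takes the bracket along a geodesic from $o$ to $d$ to $N_{od}$. As $o$ was arbitrary, all the $Z_{ad}$ are non-zero. They are also independent: the relations are homogeneous when $x_{ab}$ has degree $[b]-[a]\in\Z^C$, and $Z_{ad}$ then has degree $[d]-[a]$. Proposition \ref{nilpotent} now gives the formula.

Finally, let $e_1,\dots,e_n$ be a geodesic starting at $o$. By Proposition \ref{nilpotent}, the $x_{e_k}$ generate a subalgebra of dimension at most $\binom{n+1}2$. Since $\rho$ maps it onto $\fu_{n+1}(\CC)$, it is isomorphic to $\fu_{n+1}(\CC)$.

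The line $\CC x_e$ is an eigenspace of $G$. So it is defined over $\Q(\sqrt{-1})$, and its conjugate is $\CC x_{\bar e}$. Sending the standard generators to suitable multiples of the $x_{e_k}$ gives a homomorphism $\psi:\fu_{n+1}(\Q)\to\g\otimes\Q(\sqrt{-1})$ with $\rho\psi$ injective. By \eqref{linked}, no $e_j$ is linked to any $\bar e_k$, so the images of $\psi$ and $\bar\psi$ commute. Hence $\psi+\bar\psi$ is a homomorphism to $\g$. It is injective because $\rho\bar\psi=0$.
\end{proof}

\begin{example}
For $X_3$, the lower central quotients have dimensions $24,36,8$. For $X_5$, they have dimensions $160,480,320,160,32$.
\end{example}

\subsection{The algebraic fundamental group}

For a connected variety $X$ over an algebraically closed field, write $\cL(X,\Q_l)$ for the Lie algebra of the pro-$\Q_l$-unipotent completion of its \'etale fundamental group.

\begin{theorem}\label{alg}
Let $k$ be algebraically closed of characteristic different from $2$, and let $n\ge2$. There is a smooth projective surface $X$ over $k$ such that:
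\begin{enumerate}
\item for every $l$ invertible in $k$, the Lie algebra $\cL(X,\Q_l)$ is finite-dimensional of class exactly $n$, and contains $\fu_{n+1}(\Q_l)$;
\item for all but finitely many $l$, the maximal pro-$l$ quotient of $\pi_1(X)$ is nilpotent of class exactly $n$.
\end{enumerate}
\end{theorem}
\begin{proof}
The fundamental group of a proper variety is unchanged by extension of the algebraically closed ground field. So we may assume that $k$ is $\bar\Q$ or $\Fbar$, and we take $X=X_n$. In the second case, lift $X$ by Lemma \ref{smooth} and embed $W(k)$ in $\CC$. By the specialisation and comparison theorems (\cite{SGA1}, X and XII), the maximal pro-$l$ quotient of $\pi_1(X)$ is the pro-$l$ completion $\Pi_l$ of the fundamental group $\Pi$ of a complex surface $X_n$. Hence $\cL(X,\Q_l)\cong\g\otimes\Q_l$, with $\g$ as in Theorem \ref{top}.

The finitely generated abelian group $\Gamma_{n+1}\Pi/\Gamma_{n+2}\Pi$ has rank zero. If $l$ does not divide its order, then $\Gamma_{n+1}\Pi_l=\Gamma_{n+2}\Pi_l$. As $\Pi_l$ is pro-nilpotent, this group is trivial. The class of $\Pi_l$ is at least $n$ by the first part.
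\end{proof}

\begin{corollary}\label{universal}
Let $k$ be as above. Every finite-dimensional nilpotent Lie algebra over $\Q_l$ embeds in $\cL(X,\Q_l)$, for some smooth projective surface $X$ over $k$ with $\cL(X,\Q_l)$ finite-dimensional.
\end{corollary}
\begin{proof}
By Birkhoff's theorem \cite{Bi}, it embeds in $\fu_{n+1}(\Q_l)$ for some $n\ge2$.
\end{proof}

\begin{remark}
An embedding is the most that can be asked for, since the Heisenberg algebra $\fu_3$ is not quadratically presented. Our construction does not cover characteristic $2$.
\end{remark}

Now let $X$ be any smooth connected variety over $\Fbar$. Choose a finite field $\mathbb F_q$ over which $X$ and its base point are defined, let $F$ be the geometric Frobenius, and put $\cL=\cL(X,\Q_l)$. A subscript $w$ will denote the part of weight $-w$. By \cite{Weil2}, the space $V=\HH^1(X,\Q_l)^\vee$ equals $V_1\oplus V_2$, and $\HH^2(X,\Q_l)$ has weights $2,3,4$.

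We use the following, from \cite{Pr}, Theorem 3.2 and its proof. There is a presentation $\cL=L/J$ compatible with the weight decompositions, where $L=L(V)$ and $J\subset\Gamma_2L$. Moreover there is a weight-preserving injection
\begin{equation}\label{obstruction}
(J/[L,J])^\vee\hookrightarrow\HH^2(X,\Q_l).
\end{equation}
It sends a functional $c\ne0$ to the class of the central extension of $\pi_1(X)$ pulled back from $\exp(L/\ker c)\to\exp\cL$.

\begin{theorem}\label{commutators}
The ideal $J$ is generated by $J_2\subset\bigwedge^2V_1$ together with finitely many single commutators
$$
[t,v],\quad[t,t'],\qquad\text{where } v\in V_1\text{ and }\ t,t'\in L_2=V_2\oplus{\textstyle\bigwedge^2}V_1.
$$
\end{theorem}

Over $\CC$, relations of this shape can be read off from Morgan's model \cite{Morgan}, which is built from a normal crossings compactification. The proof below needs only an alteration. It uses Bogomolov's idea \cite{Bo} of detecting ramification of a degree two class on commuting pairs.

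\begin{proof}
Let $J'$ be the closed ideal generated by $J_2$ and all commutators of the stated forms which lie in $J$. Suppose that $J'\ne J$. Then there is a non-zero homogeneous functional $c$ on $J/(J'+[L,J])$. By \eqref{obstruction}, its weight $w$ is $3$ or $4$, and it defines a non-zero class $\kappa\in\HH^2(X,\Q_l)$ of weight $w$.

The central extension $\tilde\cL=L/\ker c$ of $\cL$ has the following property:
\begin{itemize}
\item[$(*)$] if $t\in\cL$ is conjugate under $\exp\cL$ to an element of $\cL_2$, and $[t,z]=0$, then lifts of $t$ and $z$ commute in $\tilde\cL$.
\end{itemize}
Indeed, we may assume that $t\in\cL_2$. The bracket of the lifts lies in the kernel of the extension, which is contained in $\tilde\cL_w$. So it equals the bracket of homogeneous lifts of $t$ and $z_{w-2}$. This is the image of an element of $J'$, and hence vanishes.

By \cite{dJ}, Theorem 4.1, there is a proper, surjective, generically finite map $Y\to X$, where $Y$ is the complement of a normal crossings divisor in a smooth projective variety $\bar Y$. As $X$ is smooth, pushforward is defined, and composing it with pullback gives multiplication by the degree. So $\kappa|_Y\ne0$. We will show that $\kappa|_Y$ extends to $\bar Y$.

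Let $B$ be a component of $\bar Y\setminus Y$, and let $G_B$ be a decomposition group at $B$ in the Galois group of $\Fbar(Y)$. The map $G_B\to\exp\cL$ has pro-$l$ image. On inertia it therefore factors through the tame quotient $\Z_l(1)$, on which $G_B$ acts trivially. Let $\iota\in\exp\cL$ be the image of a generator. It commutes with the image of $G_B$.

Enlarge $\mathbb F_q$ so that everything is defined over it. A Frobenius element of the arithmetic decomposition group multiplies $\log\iota$ by $q^{-1}$, and acts on $\cL$ as $\Ad(u)\circ F$ for some $u\in\exp\cL$. Since $F-1$ is invertible on every $\Gamma_r\cL/\Gamma_{r+1}\cL$, we can solve $u=hF(h)^{-1}$ by successive approximation. Then
$$
\Ad(u)\circ F=\Ad(h)\circ F\circ\Ad(h)^{-1},
$$
so $\Ad(h)^{-1}\log\iota\in\cL_2$. By $(*)$, a lift $\tilde\iota$ commutes with a lift $\tilde g$ of the image of any $g\in G_B$.

After scaling $c$, our extension of the compact group $\pi_1(X)$ is given by a cocycle with values in $\Z_l$. The residue along $B$ of its reduction modulo $l^r$ is the Hochschild--Serre edge map for inertia in $G_B$. Up to sign, this is the homomorphism $g\mapsto[\tilde\iota,\tilde g]$. So all the residues vanish, and by the Gysin sequence the reduction comes from $\HH^2(\bar Y,\Z/l^r)$. These groups are finite, so in the limit $\kappa|_Y$ comes from $\HH^2(\bar Y,\Q_l)$. That space is pure of weight $2$, contradicting $w\ge3$.

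Finitely many commutators suffice because $L_3$ and $L_4$ are finite-dimensional.
\end{proof}

\begin{corollary}
The ideal $J$ is generated by Lie polynomials of degree at most four whose quartic terms lie in $[\Gamma_2L,\Gamma_2L]$. In particular, as a metabelian Lie algebra, the maximal metabelian quotient of $\cL$ is defined by relations of bracket length at most three.
\end{corollary}
\begin{proof}
A quartic term arises only from some $[t,t']$, as the bracket of two elements of $\bigwedge^2V_1$.
\end{proof}

\begin{example}
For $\dim V\ge2$, the free three-step nilpotent Lie algebra $L(V)/\Gamma_4$ satisfies the bound of \cite{Pr}, but it is not the Malcev Lie algebra of a smooth variety over $\Fbar$. For we would have $J=\Gamma_4L$, so the generators of $J$ would equal their quartic terms, giving $\Gamma_4L\subset[\Gamma_2L,\Gamma_2L]$. This fails for $[x,[x,[x,y]]]$.
\end{example}

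Finally, we show that quartic terms are needed, even if the relations are allowed to be inhomogeneous.

\begin{theorem}\label{four}
For every prime $p$ there is a smooth surface $X$ over $\Fbar$ with the following property. For no $l\ne p$ is $\cL(X,\Q_l)$ isomorphic to a quotient of $L(\HH^1(X,\Q_l)^\vee)$ by an ideal generated by Lie polynomials of degree at most three.
\end{theorem}
\begin{proof}
Let $A$ be the square of a supersingular elliptic curve. The two axes, and the graphs of four independent endomorphisms, are six elliptic curves whose classes form a basis of $\HH^2(A,\Q_l(1))$. Any two of them have positive intersection number. Choose translates $D_1,\dots,D_6$ with no three concurrent, and put $D=\bigcup D_i$ and $X=A\setminus D$.

There is an exact sequence
\begin{multline*}
0\to\HH^1(A)\to\HH^1(X)\to\HH^2(D)^\vee(-2)\xrightarrow{\ \sim\ }\HH^2(A)\\
\to\HH^2(X)\to\HH^1(D)^\vee(-2)\to\HH^3(A).
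\end{multline*}
The last map is surjective, because $\HH^1(A)\to\HH^1(D)$ is injective. The group $\HH^1(D)$ has weights $0$ and $1$, and its part of weight $1$ has dimension $12$. Hence $V=V_1$ has dimension $4$, while $\HH^2(X)$ has dimension $0$ in weight $2$ and dimension $8$ in weight $3$. So the weight grading of $L$ is its grading by length, and \eqref{obstruction} gives
$$
J_2=0,\qquad\dim J_3\le8.
$$

Let $\iota_i\in\exp\cL$ generate the image of inertia at $D_i$. By purity of the branch locus, the elements $\log\iota_i$ generate the kernel $\Gamma_2\cL$ of $\cL\to\cL(A,\Q_l)$ as an ideal. So their components $t_i\in\cL_2$ span $\cL_2$. These components are unchanged by conjugation. Since $\iota_i$ commutes with the decomposition group, $[t_i,W_i]=0$, where $W_i\subset V$ is the plane $\HH^1(D_i,\Q_l)^\vee$.

We also have $[t_i,t_j]=0$ for $i\ne j$. To see this, map $A$ by an isogeny to a product of two elliptic curves, so that $D_i$ and $D_j$ are fibres of the two projections. At a point of $D_i\cap D_j$, this induces a universal homeomorphism of strict henselisations, taking $D$ to a normal crossing. By Abhyankar's lemma, the local pro-$l$ fundamental group of $X$ at that point is abelian. So suitable conjugates of $\iota_i$ and $\iota_j$ commute.

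Thus $[\cL_2,\cL_2]=0$. The map $(v,v')\mapsto[v,[v',t_i]]$ is therefore symmetric, and factors through the three-dimensional space $\mathrm{Sym}^2(V/W_i)$. These elements span $\cL_4$, so
$$
\dim\cL_4\le18.
$$

Suppose now that $\cL\cong L/I$, with $I$ generated by polynomials of degree at most three. Comparing the dimensions of the quotients by $\Gamma_3$ gives $I\subset\Gamma_3L$, so the generators are homogeneous cubics. Comparing the quotients by $\Gamma_4$ shows that they span a space of dimension at most $8$. Since $\dim L_4=60$, it follows that
$$
\dim\cL_4\ge60-4\cdot8=28,
$$
which is a contradiction.
\end{proof}

\end{document}
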